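\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{maint}{Main Theorem}
\newtheorem*{mainc}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Helly meets Artin in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Artin group of dimension at most two acts geometrically on a Helly graph. This covers all Artin groups of large type and the Euclidean Artin groups of types $\widetilde A_2$, $\widetilde C_2$ and $\widetilde G_2$. In particular, all two-dimensional Artin groups are biautomatic and act geometrically on injective metric spaces. The bound on the dimension is optimal: we exhibit a three-dimensional Artin group that is not Helly.
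\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper determines up to which dimension all Artin groups have Helly graphs as geometric models.

A connected graph is \emph{Helly} if balls that meet pairwise always have a common vertex. A group is \emph{Helly} if it acts geometrically (properly and cocompactly) on such a graph \cite{CCGHO}. Huang and Osajda \cite{HO21} proved that weak Garside groups of finite type and Artin groups of type FC are Helly. The \emph{dimension} of an Artin group is the largest size of a set of standard generators that generates a finite subgroup of the Coxeter group. In dimension two, type FC means that the defining graph has no triangles. We remove this hypothesis, and we show that it cannot be removed in dimension three.

\begin{maint}
\leavevmode
\begin{enumerate}
\item Every Artin group of dimension at most two is Helly.
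\item There is an Artin group of dimension three, on eleven generators, that is not Helly.
\end{enumerate}
\end{maint}

Part (1) applies to all Artin groups of large type and to all non-spherical Artin groups on three generators. Euclidean triangles and squares of commuting generators are allowed, in any combination.

The closest earlier results are the following. Hagen, Martin and Sisto \cite{HMS} proved that Artin groups of large and hyperbolic type are hierarchically hyperbolic. By Haettel, Hoda and Petyt \cite{HHP}, these groups then act properly and coboundedly on injective spaces. Those spaces need not be proper, and a hierarchically hyperbolic group need not be Helly \cite{HV}. Haettel and Huang \cite{HH} proved that $A\times\Z$ is Garside, hence Helly, for a class of Artin groups $A$ containing those of large type and rank three. This does not give the Helly property for $A$ itself.

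In the example of part (2), each maximal complete subgraph generates $\Z^3$ or the Artin group of type $\widetilde A_2$, and both are Helly. So the Helly property of an Artin group cannot be read off from its complete subgraphs. An Artin group that is not CAT(0) is constructed in \cite{OAI}; we do not use that construction. We do not classify the Helly Artin groups of dimension three or more.

\subsection{Consequences of the Main Theorem}
The following is immediate from part (1) and the properties of Helly groups collected in \cite[Theorem 1.5]{CCGHO}.

\begin{mainc}
Let $A$ be an Artin group of dimension at most two. Then:
\begin{enumerate}
\item $A$ acts geometrically on an injective metric space with a convex geodesic bicombing;
\item $A$ is biautomatic;
\item $A$ has an EZ-boundary;
\item $A$ satisfies the Farrell--Jones conjecture with finite wreath products, and the coarse Baum--Connes conjecture.
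\end{enumerate}
\end{mainc}

Graph products of Helly groups are Helly \cite{CCGHO}, so the same holds for graph products whose vertex groups are two-dimensional Artin groups or groups covered by \cite{HO21}. Biautomaticity was proved for Artin groups of almost large type in \cite{HO20}. Two of its consequences, a quadratic Dehn function and a solvable conjugacy problem, were proved for all two-dimensional Artin groups in \cite{HO19}.

\subsection{Sketch of the proof}
We single out elements of $A$, called \emph{twists}, that behave like Dehn twists. The centralizer of a twist is quasi-isometric to the product of a line and a tree. We give it an $\ell^1$-metric in which commuting twists are perpendicular, using counting quasimorphisms \cite{Brooks}. The use of quasimorphisms for this purpose comes from \cite{HMS}; see also \cite{Man}. A study of flat regions in the Deligne complex, starting from a lemma of Martin and Przytycki \cite{MPab}, gives a linear isoperimetric inequality relative to these centralizers.

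We then combine the metrics on the centralizers into a metric on $A$, in the manner of \cite{AHO}. Up to bounded errors, the relevant finite configurations are modelled on CAT(0) square complexes; compare \cite{BHS}. Since $\ell^1$ and $\ell^\infty$ agree in dimension two, the Helly hull of $A$ stays at bounded distance from $A$. Since the quasimorphisms are local, the hull is locally finite. Proving the Helly property through the hull goes back to \cite{Lang,CCGHO}. We keep track of bounded errors by nonstandard analysis.

For part (2) we show that, in a Helly model of our example, a generator lying in a triangle must translate along a main diagonal of an $\ell^\infty$-flat. Three such commuting generators are incompatible with the branching of the flat that they span.

\subsection{Organization of the paper}
Section~\ref{s:prelim} contains background and a lemma on flat corridors. Section~\ref{s:twists} describes twists, and Section~\ref{s:fill} proves the isoperimetric inequality. The two parts of the Main Theorem are proved in Sections~\ref{s:helly} and~\ref{s:example}.

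\section{Preliminaries}\label{s:prelim}

\subsection{Helly hulls}
Let $d$ be a proper, left-invariant, integer-valued metric on a group $G$. Put
\[(x|y)=\tfrac12\big(d(1,x)+d(1,y)-d(x,y)\big).\]
A function $f\colon G\to\Z$ is \emph{extremal} if $f(x)=\max_y(d(x,y)-f(y))$ for all $x$. Join two extremal functions when their sup-distance is $1$. The result is a Helly graph, the \emph{Helly hull}, whose path metric is the sup-metric. It contains $G$ isometrically via $x\mapsto d(x,\cdot)$, and the distance from $f$ to $x$ is $f(x)$; see \cite[Section 4]{CCGHO}.

\begin{lemma}\label{l:criterion}
The group $G$ is Helly provided that:
\begin{enumerate}
\item the numbers $\min f$, for $f$ extremal, are bounded;
\item for each $C$, only finitely many of the functions $y\mapsto\min\{(x|y),C\}$, $x\in G$, are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be extremal with $f(1)\le C$, and put $g(x)=d(1,x)-f(x)$. Then $|g|\le C$ and $-g(x)=\max_y(g(y)-2(x|y))$. The maximum is unchanged if $(x|y)$ is replaced by $\min\{(x|y),C+1\}$. By (2), $g$ is constant on the parts of a finite partition of $G$ that depends only on $C$. So there are finitely many such $f$. Thus the hull is locally finite. The action has a free orbit, which is coarsely dense by (1), so the action is geometric.
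\end{proof}

\subsection{Artin groups and the Deligne complex}
Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and with edges labelled by integers $m_{ss'}\ge2$. The Artin group $A=A_\Gamma$ is generated by $S$, with one relation $ss's\cdots=s'ss'\cdots$ for each edge, both sides having length $m_{ss'}$. Let $\chi\colon A\to\Z$ send all generators to $1$. For $T\subset S$ put $A_T=\gen T$, and let $T^\perp$ be the set of vertices joined to every element of $T$ by an edge labelled $2$.

Until Section~\ref{s:example} we assume that $A$ has dimension at most two. This means that the labels of each triangle satisfy $\frac1m+\frac1{m'}+\frac1{m''}\le1$. In particular $A_{T^\perp}$ is free for $T\ne\emptyset$. Since $\Z$ and free products of Helly groups are Helly, we also assume that $\Gamma$ is connected and has an edge.

The vertices of the \emph{Deligne complex} $D$ are the cosets $gA_T$, where $T$ is empty, a vertex or an edge of $\Gamma$. The \emph{rank} of $gA_T$ is $|T|$. Vertices of rank $0$ are elements of $A$ and are called \emph{chambers}. The $2$-cells are Euclidean quadrilaterals $g,\ g\gen s,\ gA_{ss'},\ g\gen{s'}$ with angles $\pi-\frac\pi m,\frac\pi2,\frac\pi m,\frac\pi2$, where $m=m_{ss'}$, and with sides of length $1$ at $g$. Edges between vertices of ranks $1$ and $2$ are \emph{mirror edges}. The chambers \emph{adjacent} to a mirror edge are the elements of its rank $1$ coset. Points outside mirror edges have trivial stabilizers. We use the following facts.
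\begin{itemize}
\item $D$ is CAT(0) and $A$ is torsion-free \cite{CD}. All elements of $A$ act as semisimple isometries.
\item The link of $gA_{ss'}$ has girth $2m$ \cite{AS}.
\item Let $\Delta=ss's\cdots$ have length $m\ge3$. The centre of $A_{ss'}$ is generated by $z_{ss'}=\Delta$ for even $m$ and by $z_{ss'}=\Delta^2$ for odd $m$. The central quotient is virtually a non-abelian free group. For $k\neq0$, the centralizer of $s^k$ in $A_{ss'}$ is $\gen{s,z_{ss'}}$ \cite[Section 2]{MPac}.
\item Let $a$ be a conjugate of a generator. All nontrivial powers of $a$ have the same fixed set, called a \emph{standard tree}. All its edges have stabilizer $\gen a$. If it contains the edge from $g\gen s$ to $gA_{ss'}$, then the neighbours of $gA_{ss'}$ in it are the cosets $g\Delta^k\gen{\Delta^{-k}s\Delta^k}$, $k\in\Z$, where $\Delta=ss'$ if $m=2$ \cite[Section 4]{MPac}.
\end{itemize}

\subsection{Walls and corridors}
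Consider a flat surface mapped to $D$ by a locally injective combinatorial map. The $2$-cells around an interior chamber form a \emph{tile}. As their angles add up to $2\pi$, the tile is a triangle coming from a triple of generators with labels $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, or a square with all labels $2$. Tiles with a common side are both squares, or both triangles with the same triple. Straight lines made of mirror edges are \emph{walls}. If a wall separates adjacent tiles with chambers $g$ and $gs^k$, we say that it has \emph{type} $s$ there, and \emph{label} $k\neq 0$ when crossed from $g$ to $gs^k$.

Let $u$ be a unit vector parallel to a wall. A labelling is \emph{$u$-coherent} if each wall not parallel to $u$ has label $+1$ when crossed in the direction $u$. Martin and Przytycki \cite[Section 3]{MPab} classify the trivial words with $2m$ syllables in $A_{ss'}$; see also \cite{Crisp}. In our terms their result reads as follows.

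\begin{lemma}\label{l:dihedral}
Label the $2m$ half-walls at a vertex by nonzero integers. The word read around the vertex is trivial if and only if the label is constant along each wall and, in case $m\ge3$, the labelling is $u$-coherent for some $u$ along one of these walls.
\end{lemma}

We call such a labelling \emph{consistent} at the vertex. A consistent labelling of a plane tiled by triangles, together with the chamber of one tile, determines a local isometry to $D$, and hence a flat in $D$.

Let $e,e'$ be mirror edges making the angle $\pi$ at a vertex of rank $2$. A \emph{half-turn} is a path of $m$ edges between them in the link. Distinct half-turns have disjoint interiors, by the bound on the girth.

\begin{lemma}\label{l:halfturn}
If there are three half-turns between $e$ and $e'$, then $e$ and $e'$ lie in one standard tree. If moreover $m\ge3$, then the labels read along each half-turn are all $+1$ or all $-1$.
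\end{lemma}

\begin{proof}
Two of the half-turns start at chambers that differ by $s^k$ with $|k|\ge2$. By Lemma~\ref{l:dihedral} they form a relation $s^kw=w\tilde s^k$ with $\tilde s$ a generator. So the stabilizers of $e$ and $e'$ meet nontrivially, and they are the same group $\gen a$. For the second claim, apply Lemma~\ref{l:dihedral} to a half-turn and its image under $a^2$.
\end{proof}

In a plane tiled by triangles, the walls are the lines $\alpha=k$, where $k\in\Z$ and $\alpha$ runs through a root system of linear forms of type $A_2$, $B_2$ or $G_2$. A vertex is \emph{special} if walls of all directions pass through it. A \emph{corridor} is the strip between two consecutive parallel walls. It is \emph{singular} unless these walls, crossed in the same direction, both have label $+1$ or both have label $-1$.

\begin{lemma}\label{l:corridor}
There is a universal constant $N_0$ with the following property. Consider a finite or infinite length of a singular corridor, with a labelling that is consistent at all its vertices. One can delete at most $N_0$ pieces of length at most $N_0$ so that each remaining piece is $u$-coherent for one of the two directions $u$ along the corridor.
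\end{lemma}

\begin{proof}
Write $\alpha[k]$ for the label of the wall $\alpha=k$ in the direction of increasing $\alpha$. Lemma~\ref{l:dihedral} gives the following rule, for $e=\pm1$.
\begin{quote}
Suppose that walls of $\alpha,\beta,\eta$ pass through a vertex, and $\eta$ is a positive combination of $\alpha$ and $\beta$. If the labels of $\alpha$ and $\beta$ differ from $-e$, then the label of $\eta$ is $e$.
\end{quote}
Let the corridor be $0\le\delta\le1$. As it is singular, there is a sign $e_0$ with $\delta[0]\ne-e_0$ and $\delta[1]\ne e_0$. Fix a direction along the corridor. Among the roots positive on this direction, those of least value form a string $\gamma,\gamma+\delta,\dots,\gamma+j\delta$ with $1\le j\le3$. Each of them forms a basis of the root lattice with $\delta$. The others lie in the cone spanned by the two ends of the string.

Let $\alpha$ and $\alpha+\delta$ belong to the string. Applying the rule on the two sides of the corridor gives
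\[\alpha[k]\ne-e_0\ \Rightarrow\ (\alpha+\delta)[k]=e_0,\qquad (\alpha+\delta)[k]\ne-e_0\ \Rightarrow\ \alpha[k-1]=e_0 .\]
So these labels equal $e_0$ before some place and $-e_0$ after it, with at most one exception. Delete a bounded piece around each of these $j$ places and around each end. On a remaining piece all walls of the string have a common label $e$. By the rule, so does every transverse wall through a special vertex of the closed corridor.

This accounts for all transverse walls, except in type $G_2$ with $\delta$ long. There the walls $\eta=3k+2$ and $\eta+\delta=3k+1$ remain, where $\eta=3\gamma+\delta$. The first meets the two sides of the corridor on the walls $\eta+\delta=3k+2$ and $\eta+\delta=3k+3$, which have label $e$. On one of the sides the label of $-\delta$ differs from $-e$, so the rule applies. The second meets the sides on the walls $\eta=3k+1$ and $\eta=3k$, and we argue in the same way with $\delta$ in place of $-\delta$.
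\end{proof}

\section{Twists and their centralizers}\label{s:twists}

\subsection{Twists and regions}
\begin{definition}
A \emph{twist} is an element $t\in A$ of one of three kinds. Each twist has a \emph{region} $P_t\subset A$, and we write $Y_t=\Min(t)\subset D$.
\begin{enumerate}
\item A \emph{standard} twist is a conjugate of a generator. Then $Y_t$ is a standard tree and $P_t=\{g: g^{-1}tg\in S\}$.
\item A \emph{dihedral} twist is an element $gz_{ss'}g^{-1}$ with $m_{ss'}\ge3$. Then $Y_t$ is a vertex and $P_t=gA_{ss'}$.
\item Let $F\subset D$ be a $u$-coherent flat tiled by triangles. The shortest translation in the direction $u$ in the reflection group of the tiling preserves types and labels. So it is the restriction of an element $t\in A$, called a \emph{Euclidean} twist. We let $P_t$ be the set of chambers in $Y_t$.
\end{enumerate}
\end{definition}

For instance, $abcabc$ is a Euclidean twist in a triangle $a,b,c$ with labels $(3,3,3)$. Such elements appear in \cite{MPab,Vas}. A Euclidean twist is determined by one tile of $F$ and the direction $u$. All twists have $\chi(t)>0$. We write $C(t)$ for the centralizer of $t$.

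\begin{lemma}\label{l:twist}
Let $t$ be a twist and let $k\ne0$.
\begin{enumerate}
\item If $t$ is Euclidean, then $Y_t$ is the union of all lines parallel to an axis of $t$. It is the product of $\R$ and a simplicial tree $B_t$. Lines of $B_t$ give $u$-coherent flats, and vertices of $B_t$ give walls lying in standard trees.
\item $Y_t=\Min(t^k)$ determines $t$, and its stabilizer is $C(t)=C(t^k)$.
\item $C(t)$ has finitely many orbits in $P_t$, and each chamber lies in finitely many regions.
\item $C(t)/\gen t$ is finitely generated and virtually free.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Keep one tile of $F$ and change the labels of the walls parallel to $u$ arbitrarily. We get flats on which $t$ acts by the same translation. Their union $Y$ is a subcomplex made of axes of $t$. Each of these axes contains an interior point of $Y$ in $D$. Indeed, it either crosses the interior of a $2$-cell, or it is a wall, and then $Y$ contains all $2$-cells along its edges. So $Y$ is open and closed in the connected union of all parallel lines, and is equal to it. The tree $B_t$ has one edge for each corridor. The last claim follows from Lemma~\ref{l:halfturn}.

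(2) This is clear for standard and dihedral twists. In the Euclidean case $B_t$ branches, so $Y_t$ determines $\pm u$, and the labels determine the sign.

(3) The elements $g^{-1}tg$ with $g\in P_t$ lie in a finite set independent of $t$.

(4) The dihedral case is known. Otherwise $C(t)/\gen t$ acts cocompactly on the tree $Y_t$ or $B_t$, with finite edge stabilizers and virtually cyclic vertex stabilizers.
\end{proof}

By (2), two twists with commuting nontrivial powers commute.

\begin{lemma}\label{l:commuting}
Let $t\ne r$ be commuting twists. Then $P_t\cap P_r\ne\emptyset$, no third twist commutes with both, and $\gen{t,r}\cong\Z^2$ has finite index in $C(t)\cap C(r)$.
\end{lemma}

\begin{proof}
The last claim holds because $r$ has infinite order in the virtually free group $C(t)/\gen t$.

Suppose that neither twist is Euclidean. Their common fixed set is nonempty and contains no edge, so it is one vertex, say $A_{ss'}$. A third twist commuting with both fixes this vertex too. If $m=2$, the only twists in $A_{ss'}$ are $s$ and $s'$. If $m\ge3$, they are $z=z_{ss'}$ and the $A_{ss'}$-conjugates of $s,s'$. Two such conjugates $a,a'$ commute only if they are equal: we get $\gen{a,z}=\gen{a',z}$, so $a'=a^{\pm1}z^j$, and $\chi(z)\ge4$ forces $a'=a$. The claims follow.

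Suppose that $t$ is Euclidean. If $r$ is elliptic, then it fixes an axis of $t$ pointwise. So $r$ is standard and fixes exactly one vertex of $B_t$, which determines $r$. If $r$ is Euclidean, then it fixes no point of $B_t$, by Lemma~\ref{l:twist}. So it has an axis in $B_t$, which gives a flat in $Y_t\cap Y_r$. In both cases the regions meet. A third twist would have the same fixed vertex or the same axis as $r$. The first is impossible. The second gives a labelling that is coherent for three directions. This is impossible too, as such a direction must bound the sector determined by the signs of the labels at a special vertex.
\end{proof}

For each twist choose, $A$-equivariantly, a locally finite tree $\Theta_t$ with a geometric action of $C(t)/\gen t$, and a map $\pi$ from $P_t$ to its vertices. For standard $t$ we make a specific choice. The vertices of $\Theta_t$ are the rank $1$ vertices of $Y_t$, and $\pi(g)=g\gen{g^{-1}tg}$. The neighbours of each rank $2$ vertex of $Y_t$ are indexed by $k\in\Z$, and we join consecutive ones. The edges coming from vertices with $m=2$ form disjoint \emph{commutation subtrees}. The one through $g\gen s$ is the Cayley tree of $A_{s^\perp}$, with vertices $gh\gen s$, $h\in A_{s^\perp}$.

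Each twist $r\ne t$ commuting with $t$ has an axis $\ell_r\subset\Theta_t$. If $r$ and $t$ are both standard, then $\ell_r$ lies in a commutation subtree.

\begin{lemma}\label{l:overlap}
There is $L$ such that no segment of length $L$ lies in two axes $\ell_r,\ell_{r'}$ with $r\ne r'$, or in a commutation subtree and the axis of a non-standard twist.
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:twist}(3) and~\ref{l:commuting}, there are finitely many $C(t)$-orbits of such $r$. So finitely many of the axes pass through a given vertex, and it suffices to exclude common rays. If $\ell_r$ and $\ell_{r'}$ share a ray, then powers of $r$ and $r'$ agree modulo $\gen t$. So $r$ and $r'$ commute, and $r=r'$ by Lemma~\ref{l:commuting}. If $t$ is standard and $r$ is not, then $\ell_r$ periodically contains edges coming from vertices with $m\ge3$.
\end{proof}

\subsection{Intersections of centralizers}
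\begin{prop}\label{p:intersect}
Let $t,t'$ be non-commuting twists and let $K=C(t)\cap C(t')$. Then one of the following holds.
\begin{enumerate}
\item $K$ is trivial, or contains $\gen r$ with finite index for a twist $r$.
\item There are $g\in A$ and $U\subset S$ such that $g^{-1}tg\in U$, the element $g^{-1}t'g$ is an $A_U$-conjugate of an element of $U$, and $K=gA_{U^\perp}g^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The torsion-free group $K$ embeds in $C(t)/\gen t$, so it is free. A twist with a nontrivial power in $K$ lies in $K$. Call $h\in K\setminus\{1\}$ \emph{generic} if no nontrivial power of $h$ is a power of a twist. If $K$ contains two twists $r,r'$, then $r^Nr'^N$ is generic for large $N$, by Lemma~\ref{l:overlap}: its axis differs from $\ell_r$ but has a long overlap with it. So either (1) holds, or there is a generic $h$. Assume the latter.

No twist $r$ commutes with all of $h,t,t'$, because the centralizer of $h$ in $C(r)$ would be virtually abelian. This has two consequences. First, $h$ is hyperbolic. Otherwise it fixes a single vertex, and $h,t,t'$ lie in its stabilizer, which is abelian or centralizes a twist. Second, the axes of $h$ are not parallel to those of a Euclidean twist $r$, since otherwise $h,t,t'$ preserve $Y_r$.

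Write $\Min(h)=\R\times B$, where $B$ is an $\R$-tree. The group $\gen{t,t'}$ fixes no point of $B$. Otherwise $[t,t']$ fixes a line of $D$ pointwise and lies in $\ker\chi$, so it is trivial. The group preserves no line of $B$. Otherwise it acts freely on the chambers of a flat and is virtually abelian. Hence $B$ has at least three ends. Flats that share a half-plane have the same kind of tiles, so all flats coming from lines of $B$ do.

Suppose that these tiles are triangles. Take three half-planes in $\Min(h)$ that branch along an axis $\ell$. A triangular tile is determined by its triple and any of its $2$-cells, so $\ell$ is a wall. Two of the three chambers adjacent to an edge of $\ell$ differ by $s^k$ with $|k|\ge2$. In the corresponding flat, $\ell$ bounds a singular corridor. The labelling is $h$-periodic, so by Lemma~\ref{l:corridor} the flat is coherent in a direction of $\ell$. This was excluded. So the tiles are squares.

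The twist $t$ is not dihedral, since $h$ is hyperbolic. If it were Euclidean, then $h$ would have an axis in $B_t$, giving a flat tiled by triangles in $\Min(h)$. So $t$ is standard, and likewise $t'$. The trees $Y_t,Y_{t'}$ contain unique axes $\ell,\ell'$ of $h$. These are the unique fixed points of $t,t'$ in $B$, so they lie on the axis of $tt'$ in $B$. Thus $\ell$ and $\ell'$ bound a strip tiled by squares. Let $U$ be the set of types of its walls parallel to $\ell$, including $\ell$ and $\ell'$. Let $g$ be a chamber of the strip lying in a rank $1$ vertex $x$ of $\ell$. Then $t,t'$ are as in (2), and $gA_{U^\perp}g^{-1}\subset K$.

Conversely, let $k\in K$. The function $d(\cdot,Y_{t'})$ on $Y_t$ is convex and $K$-invariant, so it is minimal on $\ell$ and on $k\ell$. Take a line in $Y_t$ through $x$ and $kx$ that shares one ray with $\ell$ and one with $k\ell$. It bounds a flat strip with its projection to $Y_{t'}$. This strip shares a half-strip with the previous one. So it is tiled by squares, with the same set $U$, and its transverse walls have types in $U^\perp$. Its first row contains $g$ and $kg$, which lie on the perpendiculars from $x$ and $kx$. Hence $g^{-1}kg\in A_{U^\perp}$.
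\end{proof}

\subsection{Costs}\label{ss:cost}
To each oriented segment $\omega\subset\Theta_t$ of length $L$ we attach rational numbers $\lambda(\omega)>0$ and $\mu(\omega)$.
\begin{itemize}
\item If $\omega$ lies in a commutation subtree and reads the word $h$, put $\lambda=1$ and $\mu=\chi(h)/L$.
\item Otherwise, if $\omega\subset\ell_r$, let $\lambda$ be $\chi(r)$ divided by the translation length of $r$. Put $\mu=\lambda$ if $\omega$ points in the direction of $r$, and $\mu=-\lambda$ if not.
\item In all other cases put $\lambda=1$ and $\mu=0$.
\end{itemize}
For $x,y\in P_t$, summing over the subsegments $\omega$ of length $L$ of $[\pi x,\pi y]$, define
\[h_t(x,y)=\sum\lambda(\omega),\qquad q_t(x,y)=\chi(x^{-1}y)-\sum\mu(\omega),\qquad c_t=h_t+|q_t|.\]
The \emph{cost} $c_t$ is symmetric, proper and $A$-equivariant. All these values are rational with a common denominator. The following properties are immediate from the definitions.
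\begin{enumerate}
\item[(C1)] $h_t$ is coarsely comparable to the distance in $\Theta_t$, and is additive along geodesics up to a bounded error. The defect $q_t(x,y)+q_t(y,z)-q_t(x,z)$ is bounded, and $q_t(x,t^ky)=q_t(x,y)+k\chi(t)$.
\item[(C2)] If a twist $r\ne t$ commutes with $t$, then $h_t(x,r^kx)-|k|\chi(r)$ and $q_t(x,r^kx)$ are bounded functions of $k$.
\item[(C3)] If $g^{-1}tg=s\in S$, then $h_t(g,gh)-|h|$ and $q_t(g,gh)$ are bounded for $h\in A_{s^\perp}$, where $|h|$ is the word length.
\end{enumerate}

\section{A linear isoperimetric inequality}\label{s:fill}

A \emph{hop} is a pair of chambers together with a region that contains both. A \emph{chain} is a sequence of consecutive hops. Let $H$ be the graph with vertex set $A$ in which two chambers are adjacent if they lie in a common region. Attach a triangle to each $3$-cycle that lies in a region. Attach a quadrilateral to each cycle $g,gh,ghh',gh'$ with $h\in A_T$, $h'\in A_{T'}$ and $T'\subset T^\perp$. A loop of length $k$ in one region is filled by at most $k$ triangles. Note that each vertex of $D$, viewed as a coset, lies in a region.

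\begin{prop}\label{p:fill}
Every loop of length $n$ in $H$ is filled by $O(n)$ of these cells. In particular, $H$ is Gromov hyperbolic.
\end{prop}

\begin{proof}
The second claim follows from the first by \cite[III.H.2.9]{BH}.

\smallskip\noindent\emph{Step 1: a loop in $D$.}
View the loop as a closed chain. If two hops use the same Euclidean twist, then two triangles split the chain into two nonempty closed chains of total length $n$. This can happen fewer than $n$ times. So we may assume that each Euclidean twist is used at most once.

Let $t$ be Euclidean. A \emph{transversal} for $t$ is a wall segment in a flat $F\subset Y_t$ that makes the least possible nonzero angle with the axes of $t$. It meets the walls parallel to these axes only at special vertices. Any two chambers of $P_t$ lie in a common flat, and we can travel between them along a wall parallel to the axes and then along a transversal. So a hop in $P_t$ can be replaced, within $P_t$, by boundedly many hops. One of them joins chambers adjacent to the ends of a transversal, and the others use standard twists.

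Now join the two chambers of each hop by a path in $D$. For a dihedral twist use four edges. Otherwise use an edge, then a geodesic in the standard tree or the transversal, and then another edge. We get a closed path made of $O(n)$ geodesic \emph{sides}. Each side is an edge, a \emph{tree side} or a transversal, and distinct transversals belong to distinct twists.

\smallskip\noindent\emph{Step 2: a diagram.}
Fill this path by a reduced disc diagram $E\to D$. With the induced metric, $E$ is CAT(0). \emph{Mark} the endpoints of the sides and all vertices of nonzero curvature, in the sense of the combinatorial Gauss--Bonnet formula. Positive curvature occurs only at endpoints of sides, and only finitely many angles occur. So the marked vertices have total degree $O(n)$. Hence, for each fixed $r$, only $O(n)$ $2$-cells lie within distance $r$ of marked vertices.

Fix a large constant $r_0$. Consider a point of a $2$-cell at distance at least $r_0$ from the marked vertices. On the scale of many tiles around it, $E$ is a tiled plane, or a half-plane or strip bounded by walls.

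We label the walls in $\partial E$ by attaching collars. Consider a stretch of a side that has unmarked interior vertices and borders $2$-cells. These $2$-cells form a row of half-turns. If the side lies in the standard tree $Y_a$, attach on the outside the image of this row under $a^2$. The side then has label $\pm2$. If the side is a transversal in $F$, then $F$ has two rows of half-turns along it. Each is equal to the row of $E$ or has no $2$-cell in common with it. Attach on the outside one that differs from the row of $E$. By Lemma~\ref{l:dihedral}, the labelling is now consistent at all unmarked vertices of these rows. Walls that end on a transversal have the same labels as in $F$.

\smallskip\noindent\emph{Step 3: there are $O(n)$ singular corridors.}
We represent a corridor of $E$ by its midline, prolonged in both directions until it reaches $\partial E$ or comes within distance $r_0$ of a marked vertex. The labels of its two walls are constant. By Lemma~\ref{l:corridor}, each singular corridor meets at most $N_1$ other singular corridors, for a constant $N_1$.

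Only $O(n)$ corridors have an end within a fixed distance of a marked vertex. These include all corridors that run along a side. A corridor that runs along a tree side is singular, and it is crossed by the corridors ending on that side. So only $O(n)$ singular corridors end on tree sides. It remains to count singular corridors $c$ that join two transversals, far from marked vertices. The two transversals are distinct, since they are geodesics. Let $t\ne t'$ be their twists.

At its first end, $c$ is parallel to the axes of $t$, since the corridors of $F$ in other directions are nonsingular. The two walls of $c$ meet the transversal at special vertices. At one of these vertices, the labels read along a half-turn are neither all $+1$ nor all $-1$. By Lemma~\ref{l:halfturn}, the row of $E$ is then the second row of $F$. So $E$ agrees with $F$ along this stretch, and the label of the transversal is also the same as in $F$. Suppose that no singular corridor crosses $c$. Then the labels of each family of walls are constant along $c$, so $c$ is a corridor of $Y_t$. By symmetry it is a corridor of $Y_{t'}$, coherent in the same direction. This gives $t=t'$, which is false. So some singular corridor crosses $c$.

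Among the corridors being counted, choose a pairwise disjoint subfamily of proportion at least $1/(N_1+1)$. It cuts $E$ into pieces, arranged in a tree. Each leaf piece contains a marked vertex. So all but $O(n)$ pieces are flat trapezoids between two corridors, and the subfamily falls into $O(n)$ stacks of parallel corridors. A singular corridor that crosses one member of a stack cannot end inside the stack, nor on the two transversals bounding it. So it crosses all members. Thus each stack has at most $N_1$ members.

\smallskip\noindent\emph{Step 4: cutting $E$.}
Fix $r_1$ much larger than $r_0$. Call a $2$-cell \emph{bad} if its chamber is within $r_1$ of a marked vertex. The other $2$-cells form a union of tiles. Form a graph from $\partial E$, the edges of bad cells, and those maximal wall segments in this union of tiles that border singular corridors. Where two such segments cross, either one of them ends within bounded distance, or two singular corridors cross within bounded distance. So the graph has $O(n)$ nodes and arcs. Here nodes are marked vertices, vertices of bad cells, endpoints and crossings. From each node prolong, one at a time, all walls into the union of tiles until they first hit the graph. This adds $O(n)$ nodes and arcs, and creates no angles greater than $\pi$.

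Each face is now a bad cell or a convex flat polygon bounded by walls. Cut the polygons of bounded size into their $2$-cells. A remaining polygon tiled by squares is a rectangle. Consider a remaining polygon tiled by triangles. Parallel walls through its interior have a common label $\pm1$. The polygon has a long side. On the next parallel wall, or on the side itself if that wall misses the interior, there is a special vertex at which all these families of walls are represented. By Lemma~\ref{l:dihedral} at this vertex, the labelling of the polygon is coherent. So the polygon maps into a flat of $Y_t$ for some Euclidean twist $t$.

\smallskip\noindent\emph{Step 5: the filling.}
Add an outer face for each hop of the loop. For every face, every arc in its boundary and each end of that arc, choose a chamber that belongs to the face and is adjacent to the last edge of the arc. For an outer face, choose it in the region of the hop, and in $F$ if the side is a transversal. If the edge is not a mirror edge, take its own chamber. This subdivides the loop into one polygon of $H$ for each node, face and arc, of total length $O(n)$.

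The polygon of a node lies in a coset, hence in a region. The polygon of a face lies in a region, unless the face is tiled by squares. In that case each of its four sides lies in a region, and its four corners bound one of our quadrilaterals.

The polygon of an arc has four vertices. It lies in a region if the arc is an edge or maps into a standard tree. Otherwise the arc lies, on its two sides, in flats $F\subset Y_t$ and $F'\subset Y_{t'}$ with $t,t'$ Euclidean. Let $v_1,v_2$ be the first and last vertices of the arc at which the standard tree changes. By Lemma~\ref{l:halfturn}, $F$ and $F'$ have the same chambers around $v_1$ and $v_2$. Pick such a chamber adjacent to the edge before $v_1$, and one adjacent to the edge after $v_2$. They split the polygon into two triangles in standard regions, a quadrilateral in $P_t$ and a quadrilateral in $P_{t'}$.
\end{proof}

\section{Two-dimensional Artin groups act on Helly graphs}\label{s:helly}

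\subsection{Geometry modulo bounded errors}
Fix an elementary extension of the structure formed by $A$, $\mathbb Q$ and the sets built from them. Take it $\kappa$-saturated and strongly $\kappa$-homogeneous for a sufficiently large cardinal $\kappa$; see \cite{CK}. Extensions of sets are denoted by a star. From now on twists, regions and hops may be nonstandard. Elements of $A$ are called \emph{finite}. For $x,y\in A^*$ write $x\approx y$ if $x^{-1}y$ is finite. For numbers, $\approx$ means that the difference is finite. Put $\X=A^*/{\approx}$ and $\Lambda=\mathbb Q^*/{\approx}$. The latter is a densely ordered abelian group. We use the same names for elements and subsets of $A^*$ and for their images in $\X$.

By (C1), the maps $q_t(x_0,\cdot)$ and $\pi$ identify a region $P_t\subset\X$ with the product of a \emph{vertical} line $\Lambda$ and a \emph{horizontal} $\Lambda$-tree, and $c_t$ becomes the $\ell^1$-metric. A \emph{square block} is a set $gA_T^*A_{T'}^*\subset\X$, with $T,T'$ nonempty and $T'\subset T^\perp$. With the word metric it is also a product of two $\Lambda$-trees. Regions and square blocks are called \emph{blocks}.

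A \emph{segment} is a nondegenerate geodesic in a block with one coordinate constant. It has a length in $\Lambda$. A \emph{rectangle} is a product of two segments in a block. Two segments are \emph{parallel} if they are connected by a finite sequence of rectangles, passing each time from a side to the opposite side. Every twist commutes with another twist, so by (C2) and (C3) every segment is horizontal in some region.

\begin{lemma}\label{l:regions}
If two regions meet in $\X$, then in each of them the intersection is a product of subtrees of the factors, and it has the same segments and lengths in both. In particular, a region that contains the endpoints of a segment contains it as a segment.
\end{lemma}

\begin{proof}
Translate so that $1\in\X$ lies in both regions. Then their twists $t\ne t'$ are finite, by Lemma~\ref{l:twist}(3). The intersection of bounded neighbourhoods of two subgroups lies in a bounded neighbourhood of their intersection. So the regions meet in the image of $(C(t)\cap C(t'))^*$. Apply Lemma~\ref{l:commuting}, Proposition~\ref{p:intersect}, (C2) and (C3). If $t,t'$ commute, the intersection is a plane, whose vertical direction in one region is horizontal in the other. Otherwise it is a subtree that is horizontal in both. In each case the lengths agree.
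\end{proof}

Call a segment \emph{pure} if it is vertical in some region or is a segment of a square block. Of two adjacent sides of a rectangle, at least one is pure.

\begin{lemma}\label{l:carrier}
For each oriented segment $\sigma$ there are a block $Q$ having $\sigma$ as a segment, an element $g\in A^*$ and a twist $w$ with the following properties.
\begin{enumerate}
\item Every segment $\sigma'$ parallel to $\sigma$ is parallel to it within $Q$, and every rectangle with side $\sigma'$ is a rectangle of $Q$.
\item For each such $\sigma'$, the element $g$ takes its initial point to its terminal point. Both $g$ and $w$ commute with every twist whose region contains $\sigma'$.
\item If $\sigma$ is pure, every segment that spans a rectangle with $\sigma$ is horizontal in $P_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ start at $1$. Let $V\le A$ be generated by the twists whose regions contain $\sigma$. A rectangle with side $\sigma$ either lies in a region in which $\sigma$ is vertical, or is a union of $V^*$-translates of $\sigma$. In each case below, the parallels of $\sigma$ within $Q$ are its translates by elements that preserve $Q$ and commute with $g$ and $w$. So it suffices to consider the rectangles and regions containing $\sigma$ itself.

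\emph{Case 1: $\sigma$ is vertical in $P_r$.} Take $Q=P_r$, $w=r$, and $g$ a suitable power of $r$. By the proof of Lemma~\ref{l:regions}, $\sigma$ is vertical in no other region and $V\le C(r)$. So a rectangle with side $\sigma$ is a union of vertical segments of $P_r$. Its cross segments are segments of $P_r$ by Lemma~\ref{l:regions}. They are horizontal, since a rectangle does not lie in a line.

\emph{Case 2: $\sigma$ is pure, but is vertical in no region.} After a finite translation, $\sigma$ joins $1$ to an element $g\in A_T^*$ with $T^\perp\ne\emptyset$. Choose such a description with $T$ minimal. Take $Q=A_T^*A_{T^\perp}^*$ and $w\in T$. We claim that $V=A_{T^\perp}$.

Clearly $T^\perp\subset V$. Fix $s\in T^\perp$, and let $\sigma\subset P_t$ with $t\ne s$. As $\sigma$ is nowhere vertical, the pair $s,t$ falls under Proposition~\ref{p:intersect}(2), with some $g_0$ and $U$. Thus the path of $g$ in $\Theta_s^*$ lies, apart from finite ends, in the subtree $\pi(g_0A_{U^\perp}^*)$. Minimality gives $T\subset U^\perp$. Moreover $g_0\in g_1\gen sA_{U^\perp}$ for a finite prefix $g_1$ of $g$, and $s\in U$. Hence $t\in g_0A_Ug_0^{-1}=A_U\subset A_{T^\perp}$. This proves the claim. Since $A_{T^\perp}^*$ is a horizontal subtree of $P_w$, the assertions follow from Lemma~\ref{l:regions}.

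\emph{Case 3: $\sigma$ is not pure.} By Lemma~\ref{l:commuting} and Proposition~\ref{p:intersect}, it lies in just one region $P_t$. Take $Q=P_t$, $w=t$, and $g\in C(t)^*$ representing the terminal point of $\sigma$.
\end{proof}

\begin{lemma}\label{l:link}
Two segments issuing from a point span at most one rectangle, and no three of them pairwise span rectangles. Parallel subsegments of one segment coincide, and the parallelism between them is the identity.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma~\ref{l:carrier}(1). Suppose that $\sigma_1,\sigma_2,\sigma_3$ pairwise span rectangles. Two of them are pure, say $\sigma_1$ and $\sigma_2$. Let $w_1,w_2$ be their twists from Lemma~\ref{l:carrier}. Then $\sigma_2$ is horizontal in $P_{w_1}$, so it spans a rectangle with a vertical segment of $P_{w_1}$. That segment is horizontal in $P_{w_2}$. Hence $w_1$ and $w_2$ are distinct and commute. But $\sigma_3$ is horizontal in both regions, which is impossible for commuting twists.

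Suppose that a segment $\rho$ has distinct parallel subsegments. They are opposite sides of a rectangle. All its corners lie on $\rho$, so by Lemma~\ref{l:regions} all its sides are horizontal in a region in which $\rho$ is horizontal. Two adjacent sides and a vertical segment contradict the previous paragraph. The last assertion follows from Lemma~\ref{l:carrier}(1).
\end{proof}

\subsection{Square complexes and the metric}
A \emph{broken path} is a finite concatenation of segments. A hop in $P_t$ gives a broken path with at most one horizontal and one vertical segment, whose length is its cost modulo $\approx$.

\begin{lemma}\label{l:model}
Let a finite connected graph be mapped to $\X$, with edges going to broken paths. After subdivision, the map factors through a CAT(0) square complex $Z$ with a map $Z\to\X$ that takes edges to segments and squares to rectangles.
\end{lemma}

\begin{proof}
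Each segment is represented by a hop, and $\approx$-equivalent elements are joined by finite chains that are constant in $\X$. So each loop of the graph is represented by a finite closed chain. Fill generators of the fundamental group by the transfer of Proposition~\ref{p:fill}, and replace the edges of the fillings by broken paths. By Lemma~\ref{l:regions}, the boundary of each cell becomes a broken loop in one block. It lies in a product of two subtrees spanned by finite sets, which is a simply connected finite union of segments and rectangles.

We now have finitely many segments and rectangles, glued along subsegments. Mark all endpoints, and propagate the marks across rectangles and gluings. As long as a mark passes through interior points only, it carries a small subsegment to parallel subsegments. By Lemma~\ref{l:link} it then visits each of our segments in at most one point. So only finitely many marks arise.

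Subdivide at the marks, and identify cells with the same image in $\X$. We get a square complex in which the loops of the graph are null-homotopic. By Lemma~\ref{l:link} its links are simplicial graphs without triangles. Let $Z$ be its universal cover.
\end{proof}

We call $Z$ a \emph{model}. Edges dual to one hyperplane map to parallel segments, so they have the same length. Hence an edge path in $Z$ is shortest if and only if it crosses no hyperplane twice.

\begin{lemma}\label{l:straight}
Let $x,y\in A^*$ and let $k\ge d_H(x,y)$ be finite. Take a chain from $x$ to $y$ of least total cost among those with at most $k$ hops. Its broken path is shortest among all broken paths from $x$ to $y$.
\end{lemma}

\begin{proof}
Such a chain $x_0,x_1,\dots$ exists by transfer. Take a model for its broken path and any competitor. Suppose that the lift of the former crosses a hyperplane twice. Then it contains parallel segments traversed in opposite directions, first from $p$ to $p'$ and later from $q'$ to $q$. They lie in different hops $i<j$, by Lemma~\ref{l:link} and Case 1 of Lemma~\ref{l:carrier}. Lemma~\ref{l:carrier}(2) gives $g$ with $gp=p'$ and $gq=q'$ in $\X$ that preserves the regions of both hops. Apply $g^{-1}$ to $x_i,\dots,x_{j-1}$. We get a chain with the same ends and the same number of hops. By the triangle inequality in the two regions, the costs of hops $i$ and $j$ each drop by at least the length of $[p,p']$, up to a finite error. The other costs are unchanged. This contradicts minimality.
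\end{proof}

By saturation, for each $k$ there is a constant $C_k$ with the following property. Every chain in $A$ from $x$ to $y$ with at most $k$ hops can be replaced by one with $d_H(x,y)$ hops, at an extra cost of at most $C_k$. Choose $k$ so that $k$-local geodesics in the hyperbolic graph $H$ are uniform quasi-geodesics \cite[III.H.1.13]{BH}. Fix a positive integer $M>C_k$ and define
\[d(x,y)=\min\sum_i\big(M+c_{t_i}(x_{i-1},x_i)\big),\]
the minimum being over all chains from $x$ to $y$. This is a proper left-invariant metric on $A$. We rescale all lengths so that it is integer-valued. A chain realizing the minimum is \emph{optimal}. By the choice of $M$, optimal chains are $k$-local geodesics, hence uniform quasi-geodesics, in $H$. It follows from Lemma~\ref{l:straight} that if $d_H(x,y)$ is finite, then $d(x,y)$ modulo $\approx$ is the least length of a broken path from $x$ to $y$.

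Subdividing the hops of an optimal chain and using (C1) gives a constant $C_0$ such that:
\begin{enumerate}
\item[(G)] any $x,y$ are joined by a sequence of points $p$, with steps at most $C_0$, each satisfying $d(x,p)+d(p,y)\le d(x,y)+C_0$.
\end{enumerate}

For elements of $A^*$ write $p\in I(x,y)$ if $d(x,p)+d(p,y)\approx d(x,y)$. Gromov products in $H$ are written $\langle y|y'\rangle_x$.

\begin{lemma}\label{l:far}
There is a finite $N$ with the following property. If $v$ is a vertex of an optimal chain from $x$ to $y$, and $d_H(x,v)\le\langle y|y'\rangle_x-N$, then $v\in I(x,y')$.
\end{lemma}

\begin{proof}
Take an optimal chain from $x$ to $y'$. The two chains stay within a uniform $H$-distance $R$ of each other up to distance $\langle y|y'\rangle_x$ from $x$. On the first chain pick $v^-$ before $v$ and $v^+$ after $v$, at finite $H$-distances from $v$ that are large in terms of $R$. Pick $z^\pm$ on the second chain within $R$ of $v^\pm$. If $d_H(x,v)$ is finite, take $v^-=z^-=x$ instead.

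Take a model for the subchain from $v^-$ to $v^+$, for chains of at most $R$ hops from $v^\pm$ to $z^\pm$, and for shortest broken paths between $z^-,v,z^+$. Suppose that a hyperplane separates $v$ from both $z^-$ and $z^+$. It crosses both paths $v\to v^\pm\to z^\pm$, but it crosses the optimal subchain at most once. So it crosses one of the two short chains and also the opposite path. By Lemmas~\ref{l:carrier}(2) and~\ref{l:commuting}, hops containing parallel segments are within $H$-distance $3$. This contradicts the choice of $v^\pm$. So $v\in I(z^-,z^+)$, and hence $v\in I(x,y')$.
\end{proof}

For $x\in A^*$ let $x_0=1,x_1,\dots$ be the vertices of an optimal chain from $1$ to $x$, with $x_k=x$ past its end. Apply Lemma~\ref{l:far} from the base point $1$, or from $x$ and then from $y$. We obtain:
\begin{enumerate}
\item[(F1)] If $\langle x|y\rangle_1$ is infinite, then $x_k\in I(1,y)$ for all $k\le\langle x|y\rangle_1-N$. For finite $k$ we also have $x_k\in I(1,y_l)$ for all large finite $l$.
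\item[(F2)] If $\langle x|y\rangle_1$ is finite, then $(x|y)\approx(x_k|y_l)$ for all large finite $k,l$.
\end{enumerate}

\subsection{The hull is at bounded distance from $A$}
\begin{lemma}\label{l:direction}
Let $\mathcal A\subset A^*$ be a nonempty internal set with $(x|y)$ infinite for all $x,y\in\mathcal A$. Then some infinite $p$ lies in $I(1,x)$ for all $x\in\mathcal A$.
\end{lemma}

\begin{proof}
Suppose first that some $x\in\mathcal A$ has $x_k$ finite for all finite $k$. By (F2), all products $\langle x|y\rangle_1$ with $y\in\mathcal A$ are infinite, and so is their minimum. By (F1) we can take $p=x_k$ for a suitable infinite $k$.

Otherwise, say that two segments issuing from $1$ have the same \emph{germ} if they share an initial subsegment. Call two germs adjacent if they have representatives spanning a rectangle. By Lemma~\ref{l:link} this graph has no triangles. For $x\in\mathcal A$, let $J(x)$ be the set of germs of segments from $1$ to points of $I(1,x_k)$, with $k$ finite.

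In a CAT(0) square complex, distinct first edges of two geodesics with the same ends span a square. Using models, we see that distinct germs in $J(x)$ are adjacent. For $x,y\in\mathcal A$, (F1) or (F2) gives finite $k,l$ with $(x_k|y_l)$ infinite. In a model, a first edge from $1$ towards the median of $1,x_k,y_l$ gives a germ in $J(x)\cap J(y)$. Pairwise intersecting cliques in a graph without triangles have a common vertex. So one germ lies in all $J(x)$. Represent it by a segment $\sigma$ from $1$ to $p_0$.

All products $(x|p_0)$ with $x\in\mathcal A$ are infinite, and so is their minimum $r$. Let $p$ be the point of $\sigma$ at distance $r$ from $1$. Given $x\in\mathcal A$, take a finite $k$ with $(x_k|p_0)\approx(x|p_0)$. Take a model for $\sigma$ and shortest broken paths from its ends to $x_k$. No two consecutive edges of the lift of $\sigma$ span a square, since together with a vertical segment they would contradict Lemma~\ref{l:link}. So this lift is convex, and it contains the median of $1,p_0,x_k$. The median is at distance at least $r$ from $1$. Hence $p\in I(1,x_k)\subset I(1,x)$.
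\end{proof}

\begin{prop}\label{p:cobounded}
The metric $d$ satisfies condition (1) of Lemma~\ref{l:criterion}.
\end{prop}

\begin{proof}
If not, then after a translation there is an internal extremal function $f$ with $R=\min f=f(1)$ infinite. Let $\mathcal A$ be the set of $x$ with $d(1,x)-f(x)\ge R/2$. It is nonempty, and $(x|y)\ge R/2$ for $x,y\in\mathcal A$. Take $p$ from Lemma~\ref{l:direction}. By (G) we may assume that $d(1,p)\le R/4$. For $x\in\mathcal A$,
\[d(p,x)-f(x)\approx d(1,x)-f(x)-d(1,p)\le R-d(1,p).\]
For $x\notin\mathcal A$ we have $d(p,x)-f(x)\le3R/4$. Since $d(1,p)$ is infinite, we get $f(p)<R$, a contradiction.
\end{proof}

\subsection{The hull is locally finite}
\begin{prop}\label{p:finite}
The metric $d$ satisfies condition (2) of Lemma~\ref{l:criterion}.
\end{prop}

\begin{proof}
Suppose that for some $C$ there are infinitely many distinct functions. By saturation, two elements of $A^*$ of the same type give distinct functions. By homogeneity, an automorphism $\theta$ of the extension takes one to the other. Note that $\theta$ fixes all standard objects. So it suffices to prove the following two statements for all $x,y\in A^*$ and all automorphisms $\theta$, and to apply them to $\theta$ and $\theta^{-1}$.

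\smallskip\noindent\emph{(a) If $(x|y)$ is infinite, then so is $(\theta x|y)$.}
By (F1), or by (F2) and a median in a model, some infinite point lies in $I(1,x)\cap I(1,y)$. By (G) there are a finite $C'$ and elements $p\in A$ with $d(1,p)$ arbitrarily large such that $(x|p)$ and $(y|p)$ are at least $d(1,p)-C'$. As $(\theta x|p)=(x|p)$, the triangle inequality gives
\[(\theta x|y)\ge(\theta x|p)+(y|p)-d(1,p)\ge d(1,p)-2C'.\]

\smallskip\noindent\emph{(b) If $(x|y)$ is finite, then $(\theta x|y)\ge(x|y)$.}
By (F1), $\langle x|y\rangle_1$ is finite. By Lemma~\ref{l:far}, an optimal chain from $x$ to $y$ has a finite subchain $\beta$, at finite $H$-distance from $1$, whose ends satisfy $x'\in I(1,x)$ and $y'\in I(1,y)$. Then $1\in I(x',y')$. Take a model $Z$ for $\beta$ and for shortest broken paths from $x'$ to $1$ and from $1$ to $y'$. Both routes from $x'$ to $y'$ lift to geodesics. Call a hyperplane, and its dual edges, \emph{left} if it separates $x'$ from $1$.

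We now apply $\theta$ to the left edges only. To each vertex of $Z$ with a representative $v\in A^*$ of its image we assign an element $\Phi(v)\in A^*$. We require that $\Phi(1)=1$ at the lift of $1$, that $\Phi(vg)=\Phi(v)g$ for $g\in A$, and that for adjacent vertices
\[\Phi(v)^{-1}\Phi(v')=\begin{cases}\theta(v^{-1}v')&\text{if the edge is left,}\\ v^{-1}v'&\text{otherwise.}\end{cases}\]
This rule does not depend on the representatives, since $\theta$ fixes $A$. We check it around a square. The corners of a rectangle have representatives $v,vh,vhh',vh'$ with $h\in V^*$ and $h'\in V'^*$, for commuting subgroups $V,V'\le A$. Namely, these are $\gen t$ and $C(t)$, or $A_T$ and $A_{T'}$. Since $\theta$ preserves $V^*$ and $V'^*$, the two elements still commute after $\theta$ is applied to either or both. As $Z$ is simply connected, $\Phi$ is well defined. We have $\Phi(x')=\theta x'$ and $\Phi(y')=y'$.

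Consider a hop of $\beta$ in a region $P_t$. If it is constant in $\X$, then $\Phi$ just translates it. Otherwise choose representatives $v_0,\dots,v_n\in P_t$ of the vertices along it, where $v_0,v_n$ are the ends of the hop. On the pair $v_{j-1},v_j$ the map $\Phi$ agrees with a map $\Phi_j$ that is a left translation, or $\theta$ followed by a left translation. Such maps carry regions, trees and the weights $\lambda,\mu$ to regions, trees and weights. The maps $\Phi_j$ and $\Phi_{j+1}$ agree on $v_jA$. So they send $t$ to the same twist, and they agree on all balls of finite radius about $\pi v_j$. In particular the $\Phi(v_j)$ lie in one region.

The concatenation of the geodesics $[\pi v_{j-1},\pi v_j]$ backtracks only by finite amounts. The concatenation of their images therefore has the same backtracking, and the same weights near the junctions. So $\Phi$ does not change the finite numbers
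\[h_t(v_0,v_n)-\sum h_t(v_{j-1},v_j)\quad\text{and}\quad q_t(v_0,v_n)-\sum q_t(v_{j-1},v_j).\]
The finite terms $q_t(v_{j-1},v_j)$ are unchanged. The infinite ones have a common sign, which $\theta$ preserves. Hence $c_t(v_0,v_n)-\sum c_t(v_{j-1},v_j)$ is unchanged as well.

Let $\Sigma$ be the sum of the costs of all left steps in $\beta$. We have shown that $\Phi(\beta)$ is a chain from $\theta x'$ to $y'$ with the same number of hops, whose cost is changed by exactly $\theta\Sigma-\Sigma$. Put $\Sigma'=d(x,x')+\Sigma$. Then
\[d(\theta x,y)\le d(\theta x,\theta x')+d(\theta x',y')+d(y',y)\le d(x,y)+\theta\Sigma'-\Sigma'.\]
The chain $\beta$ crosses each left hyperplane once, so $\Sigma'\approx d(1,x)$. Since $\theta$ fixes the finite difference, $\theta\Sigma'-\Sigma'=d(1,\theta x)-d(1,x)$. This proves (b).
\end{proof}

Part (1) of the Main Theorem follows from Lemma~\ref{l:criterion} and Propositions~\ref{p:cobounded} and~\ref{p:finite}.

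\section{A three-dimensional Artin group that is not Helly}\label{s:example}

Start with the defining graph of $\gen w\times F(u,u_1)\times F(v,v_1)$, which is the cone on a square with all labels $2$. At each of the vertices $u,v,w$ attach a triangle with labels $(3,3,3)$. The resulting Artin group $G$ has eleven generators and dimension three.

\begin{theorem}\label{t:example}
The group $G$ is not Helly.
\end{theorem}

\subsection{Tools}
Suppose that $G$ acts geometrically on a Helly graph, with base vertex $o$. Let $X$ be the injective hull of its vertex set. We use the following known facts.
\begin{itemize}
\item $X$ is proper and finite-dimensional, $G$ acts on it geometrically, and it has an equivariant consistent convex geodesic bicombing \cite{CCGHO,DL15}.
\item Each subgroup $\Z^n\le G$ acts as a lattice of translations on an isometrically embedded $n$-dimensional normed space in $X$ \cite{DL16}.
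\item Stable translation lengths of elements of $G$ are rational \cite{HaO,Hae}.
\item The injective hull of a real normed space is a Banach space containing it as a linear subspace \cite{Isbell,Rao}. A finite-dimensional injective normed space is linearly isometric to some $\ell^\infty_n$ \cite{Nachbin}.
\end{itemize}
Convexity always refers to the bicombing. Distance functions, Busemann functions and displacement functions are convex. Each sublevel set of the displacement of $z$ lies in a bounded neighbourhood of $C(z)o$, where $C(z)$ is the centralizer in $G$. So bicombing geodesics between points of $C(z)o$ stay uniformly close to $C(z)o$.

The Salvetti complex of $G$ consists of the Salvetti complex of $\Z\times F_2\times F_2$ and three aspherical $2$-complexes made of hexagons, glued along circles. Its universal cover $\widetilde S$ is contractible and three-dimensional, and no hexagon is a face of a $3$-cell. We move chains between $X$ and $\widetilde S$ by an equivariant homotopy equivalence. We use repeatedly that a finite $n$-cycle in $\widetilde S$ has coefficient zero on every $n$-cell that is not a face of an $(n+1)$-cell.

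\begin{lemma}\label{l:norm}
The norms associated to $\gen{u,v,w}$, and to $\gen{a,z_{ab}}$ for an edge $ab$ labelled $3$, are $\ell^\infty$-norms.
\end{lemma}

\begin{proof}
Let $V\subset X$ be the normed space, of dimension $n$. Its injective hull embeds in $X$, extending the inclusion. If $V$ is not injective, then large spheres of $V$ bound hemispheres far from $o$. On the other hand, $V$ gives a nonzero locally finite $n$-cycle in $\widetilde S$. It is made of $3$-cubes in the first case, and of hexagons of $A_{ab}$ in the second. A large ball of $V$ together with a hemisphere then gives a finite cycle with a nonzero coefficient on such a cell. This is impossible.
\end{proof}

\subsection{A dichotomy}
For $z\ne1$ let $B_z$ be the Busemann function of the positive ray of an axis of $z$. For $g\in C(z)$ put $\nu(g)=(B_z+B_{z^{-1}})(go)$.

\begin{lemma}\label{l:dichotomy}
Suppose that $C(z)/\gen z$ has infinitely many ends. Then one of the following holds.
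\begin{enumerate}
\item $\nu$ is proper on $C(z)/\gen z$. We then call $z$ \emph{diagonal}.
\item $\nu$ is bounded, and there is a homomorphism $\varphi_z\colon C(z)\to\R$ with $B_z(gx)=B_z(x)-\varphi_z(g)+O(1)$. We then call $z$ \emph{axial}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be the translation length of $z$. For vertices $x,y$ put
\[\delta(x,y)=\liminf_{n\to\infty}\big(d(x,z^ny)-n\tau\big).\]
This function is $C(z)$-invariant and satisfies the triangle inequality. It takes values in a discrete subgroup of $\R$, as $\tau$ is rational. For $y\in C(z)o$, the sequence is monotone up to a uniform error. Up to uniform errors, $B_z=\delta(\cdot,o)$ and $\nu(g)=\delta(o,go)+\delta(go,o)$.

Let $\nu(g)\le R$. For any vertex $x$, and for $k$ and $n-k$ large,
\[d(x,z^ko)+d(z^ko,z^ngo)\le d(x,z^ngo)+R+O(1).\]
By the Helly property for three balls, some geodesic from $x$ to $z^ngo$ passes within $R'=R+O(1)$ of $z^ko$. Therefore
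\[\delta(x,go)=\min_{d(o,p)\le R'}\big(\delta(x,p)+\delta(p,go)\big).\]
So, up to additive constants, there are only finitely many functions $\delta(\cdot,go)$ with $\nu(g)\le R$. Let $K\le C(z)$ be the stabilizer of $\delta(\cdot,o)$ modulo constants. Then $\nu$ is bounded on $K$, and each sublevel set of $\nu$ lies in finitely many cosets $gK$. Since $\nu$ is bounded on each double coset of $K$, the subgroup $K$ is commensurated.

If $K/\gen z$ is finite, then (1) holds. Otherwise it accumulates on a nonempty closed invariant set of ends of $C(z)/\gen z$, hence on all ends. So for each $g\in C(z)$, some bicombing geodesic between two points of $Ko$ passes uniformly close to $g\gen zo$. By convexity $\nu$ is bounded, and so $K$ has finite index. The additive constants define a homomorphism $K\to\R$. It is the restriction of the homogenization of the quasimorphism $g\mapsto-B_z(go)$. A homogeneous quasimorphism that is a homomorphism on a subgroup of finite index is a homomorphism. This gives (2).
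\end{proof}

The lemma applies to each $z_{ab}$, whose centralizer is $A_{ab}$. It also applies to $a\in\{u,v,w\}$. Indeed, $G$ splits over $\gen a$ with the triangle group at $a$ as one factor. So $C(a)/\gen a$ is the free product of the two infinite groups coming from the factors. The other generators of the triangle are conjugate to $a$.

Suppose that $z$ lies in one of the groups of Lemma~\ref{l:norm}. On that group, up to a bounded error, $\nu$ is the difference between the largest and the smallest norming functional of $z$. So a diagonal $z$ points to a vertex of the unit cube. An axial $z$ points to the interior of a facet, and $\varphi_z$ restricts to its norming functional.

\begin{lemma}\label{l:diagonal}
The elements $u,v,w$ are diagonal.
\end{lemma}

\begin{proof}
Otherwise the generators $a,b,c$ of one of the triangles are all axial. Put $z=z_{ab}=(ab)^3$.

We first show that $\varphi_a(z)\ne0$. If $\varphi_a(z)=0$, then $z$ points to the midpoint of a side of the unit square of $\gen{a,z}$, so $z$ is axial. As $\varphi_z$ is a homomorphism on $A_{ab}$, we get $\varphi_z(a)=\varphi_z(z)/6\ne0$. Choose $h\in C(a)$ so that $z^n$ and $hz^n$ tend to different ends of $C(a)/\gen a$. The function $B_z(x)+B_z(h^{-1}x)$ is unbounded below on $\gen ao$. So the Gromov product of $z^no$ and $hz^no$ at $o$ tends to infinity. However, the bicombing geodesic between these two points passes uniformly close to $\gen ao$. The functions $B_a$ and $B_{a^{-1}}$ are bounded at its ends, hence bounded above along it. So it passes uniformly close to $o$, a contradiction.

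Conjugation by $aba$ gives $\varphi_b(z)=\varphi_a(z)$. So $B_a+B_b$ is unbounded below on $\gen zo$, and the Gromov product of $a^no$ and $b^no$ at $o$ tends to infinity. The same holds for the other two pairs. The union of all geodesics between two points is convex, hence contractible. The three such sets for $a^no,b^no,c^no$ are far from $o$. They have a common point, since $X$ is injective. So the triangle formed by the three bicombing geodesics bounds a $2$-chain far from $o$.

The side from $a^no$ to $b^no$ stays close to $A_{ab}o$. Push it into the subcomplex of $\widetilde S$ belonging to $A_{ab}$, close it up with the paths $a^n$ and $b^n$ from $1$, and fill it there. For large $n$, this filling has a nonzero coefficient on an $ab$-hexagon containing the edge from $1$ to $a$. Do the same for the other two sides. The sum of the three fillings has the triangle as its boundary. Together with the chain far from $o$, it gives a $2$-cycle with a nonzero coefficient on a hexagon. This is impossible.
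\end{proof}

\subsection{Proof of Theorem~\ref{t:example}}
Let $V\cong\ell^\infty_3$ be the flat of $\gen{u,v,w}$. By Lemma~\ref{l:diagonal}, the elements $u,v,w$ translate along three distinct main diagonals. We may choose coordinates in which these are spanned by $(1,-1,-1)$, $(1,1,-1)$ and $(1,1,1)$, respectively. The element $u_1$ moves the $vw$-plane by a bounded amount, and $v_1$ moves the $uw$-plane by a bounded amount.

For large $n$, consider the points $p=(2n,0,0)$ of the $uw$-plane and $q=(0,0,-2n)$ of the $vw$-plane. They are at distance $2n$ from each other and at distance $n$ from the $w$-axis. So the four points $p,u_1p,q,v_1q$ are pairwise at distance at most $2n+O(1)$. As $X$ is injective, some point $m$ is within $n+O(1)$ of all four.

Let $\sigma\subset V$ be the straight segment from $(n,-n,-n)$ to $(n,n,-n)$. Its points are at distance $n$ from both $p$ and $q$. The segments $\sigma,u_1\sigma,u_1v_1\sigma,v_1\sigma$ form a loop, up to gaps of bounded length. Each of them lies within $n+O(1)$ of one of $p,u_1p$ and of one of $q,v_1q$. By convexity, so does the cone over it from $m$. Every point of the $w$-axis is at distance at least $2n$ from $p$ or from $q$. Hence the loop bounds a disc at distance at least $n-O(1)$ from the $w$-axis.

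In $\widetilde S$, the loop is homotopic, far from the $w$-axis, to the boundary of a large rectangle in the product of the Cayley trees of $F(u,u_1)$ and $F(v,v_1)$. This rectangle contains a fixed square near $1$. The cochain that counts the $\gen w$-translates of this square is a cocycle, since each translate lies in exactly two $3$-cubes, which join it to the neighbouring translates. It is supported near the $w$-axis, so it vanishes on the disc. But it takes the value $\pm1$ on the rectangle. This contradiction proves Theorem~\ref{t:example}, and with it part (2) of the Main Theorem. \qed

\end{document}
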